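\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sI}{\mathcal I}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\begin{center}
{\Large\bf Sums of Four Cubes with Paired Coefficients:\\ The Hasse Principle}

\vspace{\baselineskip}
(Claude. Autonomous unpublished manuscript)

\vspace{1.5\baselineskip}
{\bf ABSTRACT}
\end{center}

A diagonal cubic form in four variables is expected to represent every
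integer that it represents locally. This paper studies the forms
$a(x^3+y^3)+b(z^3+w^3)$ with $a$ and $b$ coprime. We prove the integral
Hasse principle for all of them with $a\not\equiv\pm b\pmod 9$: an integer
represented modulo $63$ has infinitely many representations. For example,
every integer has the form $x^3+y^3+3z^3+3w^3$. When $a\equiv\pm b\pmod 9$
we prove the same for all integers $n\not\equiv\pm4a\pmod 9$. The excluded
case contains the unsolved part of the classical four cubes problem, and we
do not settle it. The proofs are unconditional. We construct pencils of Pell
conics attached to fixed real quadratic fields, and use a sieve to find a
member whose ring class group is small enough to control.

\vspace{\baselineskip}
\noindent
Keywords: Sums of cubes, integral Hasse principle, Pell conics, sieve methods

\section{Introduction}

Take two integer cubes, of either sign, and add three times the sum of two
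more. Small integers are easy to reach in this way:
\begin{align*}
13&=2^3+2^3+3(0^3-1^3), & 22&=3^3-2^3+3(0^3+1^3),\\
23&=3^3-1^3+3(0^3-1^3), & 41&=4^3+1^3+3(0^3-2^3).
\end{align*}
The traditional way to reach all integers is by polynomial identities, such
as $6t=(t+1)^3+(t-1)^3-t^3-t^3$ for ordinary sums of four cubes. The four
integers above are congruent to $\pm4$ modulo $9$, however, and no identity
in linear polynomials represents such an integer by
$x^3+y^3+3z^3+3w^3$ (see the remark in \S6).

This paper concerns the more general equation
\begin{equation}\label{main}
a(x^3+y^3)+b(z^3+w^3)=n,
\end{equation}
where $a$ and $b$ are nonzero integers. After removing a common factor we may
suppose them coprime. The form satisfies the {\em integral Hasse principle}
if \eqref{main} is soluble in integers whenever it is soluble to every
modulus. Call the triple $(a,b,n)$ {\em exceptional} if
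\begin{equation}\label{exc}
a\equiv\pm b\pmod 9\qquad\text{and}\qquad n\equiv\pm4a\pmod 9 .
\end{equation}
Our main result, Theorem~\ref{thmain}, is the following.
\begin{quote}
{\em If \eqref{main} is soluble modulo $63$ and $(a,b,n)$ is not exceptional,
then \eqref{main} has infinitely many integer solutions.}
\end{quote}
This settles the integral Hasse principle for every form in the family with
$a\not\equiv\pm b\pmod 9$. For instance $x^3+y^3+k(z^3+w^3)$ represents all
integers for $k=2,3,4,5,6$. The method does not reach the exceptional
triples, so it does not show that every integer is a sum of four cubes.

If $x+y$ and $z+w$ are both fixed, then \eqref{main} becomes a Pell conic.
Its integer points are governed by the class group of a quadratic field
which varies with the conic, and about which little can be proved. We use
other conics, which come in families with a {\em fixed} real quadratic field.
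Only the conductor varies, and it can be taken to be a constant times a
product of two primes.

In \S2 we construct these conics on the surface obtained by fixing $x+y$
alone. Each family depends on a rational parameter satisfying local
conditions, which we call a {\em seed}.

In \S3 we show that seeds exist globally when they exist locally, under a
mild hypothesis. They give infinitely many real quadratic fields.

In \S4 we prove a sieve theorem. Among a bounded number of fields it finds
one field and two primes such that a norm equation is soluble, and a given
unit has almost maximal order modulo both primes.

In \S5 we combine these results with class field theory to obtain a criterion
for the surface to have infinitely many integral points.

In \S6 we check the local conditions for \eqref{main} and prove the main
result. In \S7 we explain why the exceptional triples escape the method, and
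list some open problems.

The case $a=b=1$ has a long history; see Mordell~\cite{Mo36} and Schinzel and
Sierpi\'nski~\cite{SS58}. The closest earlier result is the theorem of
Demjanenko~\cite{De66}, proved by identities, that every
$n\not\equiv\pm4\pmod 9$ is a sum of four cubes. The surfaces of \S2 are, over
$\qq$, those in the problem of a square and two cubes posed by Jagy and
Kaplansky~\cite{JK95}. Grechuk~\cite{Gr26} surveys constructive methods for
cubic equations. Substitutions which make a cubic polynomial a norm occur in
Iyer~\cite{Iy25} and in Grechuk and Agbanwa~\cite{GA26}, and identity
\eqref{ident} below is of a related kind. Integral points on pencils of Pell
conics have been studied through $2$-descent by Harpaz~\cite{Ha19}, using the
theorem of Green, Tao and Ziegler, and by Uppal~\cite{Up23}, assuming
Schinzel's hypothesis.

Several of our tools are borrowed. The auxiliary quadric in \S3 comes from
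descent on Ch\^atelet surfaces, as in Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer~\cite{CSS87}. Artin's primitive root conjecture was used to
solve congruences by units by Cooke and Weinberger~\cite{CW75}. The way of
avoiding that conjecture by trying several generators is due to Gupta and
Murty~\cite{GM84} and Heath-Brown~\cite{HB86}, and was applied to units by
Narkiewicz~\cite{Na88}. We detect norms by Iwaniec's half-dimensional
sieve~\cite{Iw76}, combined with a vector sieve inequality in the manner of
Br\"udern and Fouvry~\cite{BF94}.

\paragraph{Notation.}
We write $\ord_p$ for the $p$-adic valuation, $(\cdot,\cdot)_p$ for the Hilbert
symbol, and $\omega(d)$ for the number of distinct prime factors of $d$. For
a set $\Sigma$ of places, a {\em $\Sigma$-unit} is a rational number which is
a unit at every prime outside $\Sigma$.

\section{A Pencil of Conics}

In this section we fix $N\in\qq^\times$ and consider the smooth affine surface
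\begin{equation}\label{surf}
S:\qquad u^2+3hv^2+h^3=N .
\end{equation}

\begin{defi}
An {\em integral structure} on $S$ is a family of open sets
$\sU_p\subset S(\qq_p)$, one for each prime $p$, which are stable under
$u\mapsto-u$ and under $v\mapsto-v$, and equal to $S(\zz_p)$ for all but
finitely many $p$. A rational point is {\em integral} if it lies in every
$\sU_p$.
\end{defi}

Fix an integral structure. Let $\Sigma_0$ be the finite set of primes $p$ for
which $p<100$, or $\ord_pN\ne0$, or $\sU_p\ne S(\zz_p)$. For a parameter $s$ put
\[
A=4N(N-s^3),\qquad \kappa=-3s(s^3+8N).
\]

\begin{defi}
An element $s\in\qq_p$ is a {\em $p$-adic seed} if $N\kappa-3Ah$ is a nonzero
square in $\qq_p$ at some point $(u,v,h)\in\sU_p$. A {\em seed} is a rational
number $s$ which is a $p$-adic seed for every $p$, and for which $\kappa\ne0$
and $A$ is positive and not a square.
\end{defi}

The $p$-adic seeds form an open set. For the rest of this section $s$ is a
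seed. For $\lambda\ne0$ consider the conic
\[
C_\lambda:\qquad t^2-Ar^2=\Phi(\lambda),\qquad\text{where }\
\Phi(\lambda)=\kappa(N-A\lambda^2).
\]

\begin{lemma}\label{lemap}
For $(t,r)\in C_\lambda$ put
\[
h=\frac{\kappa\lambda^2-r^2}{3},\qquad U=2h+s,\qquad V=(4N-s^3)h+6Ns,
\]
\begin{equation}\label{uv}
u=\frac{rtU-3hV}{\kappa s\lambda},\qquad v=\frac{tU+rV}{\kappa s\lambda}.
\end{equation}
Then $t^2=N\kappa-3Ah$, and $(u,v,h)$ lies on $S$.
\end{lemma}

\begin{proof}
The first assertion is the equation of $C_\lambda$ rewritten. Comparing the
four coefficients of the two cubics in $h$ gives the identity
\begin{equation}\label{ident}
(N\kappa-3Ah)U^2+3hV^2=\kappa s^2(N-h^3).
\end{equation}
Hence
$u^2+3hv^2=(r^2+3h)(t^2U^2+3hV^2)/(\kappa s\lambda)^2=N-h^3$.
\end{proof}

Let $K=\qq(\sqrt A)$ and let $T$ be its torus of elements of norm one. We
identify $(t,r)$ with $\zeta=t+r\sqrt A$, so that $T$ acts on $C_\lambda$.
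Let $\Omega_p(\lambda)$ be the set of points of $C_\lambda(\qq_p)$ which
Lemma~\ref{lemap} sends into $\sU_p$. Changing the sign of $\zeta$ changes that
of $v$, and changing the sign of $\lambda$ changes those of $u$ and $v$. Thus
\begin{equation}\label{sym}
\Omega_p(\lambda)=-\Omega_p(\lambda)=\Omega_p(-\lambda).
\end{equation}

\begin{lemma}\label{lebad}
For each prime $p$ there are a nonempty open set
$\Lambda_p=-\Lambda_p\subset\qq_p^\times$ and a compact open subgroup
$G_p\subset T(\qq_p)$ such that, for every $\lambda\in\Lambda_p$, we have
$\Phi(\lambda)\ne0$ and $\Omega_p(\lambda)$ contains an orbit of $G_p$.
\end{lemma}

\begin{proof}
Choose $(u,v,h)\in\sU_p$ and $t\in\qq_p^\times$ with $t^2=N\kappa-3Ah$. After
a small perturbation, $h\ne0$ and $h^3\ne N$. In the algebra
$\qq_p[\iota]/(\iota^2+3h)$ write
\[
u+v\iota=(tU+V\iota)(\xi+\eta\iota).
\]
By \eqref{ident}, $\xi^2+3h\eta^2=1/(\kappa s^2)$. If $\eta\ne0$, put
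$\lambda_0=1/(\kappa s\eta)$ and $r=\xi/\eta$. Then
$r^2+3h=\kappa\lambda_0^2$, and $\zeta_0=t+r\sqrt A$ is a point of
$C_{\lambda_0}$ with image $(u,v,h)$. Moving $(u,v)$ slightly with $h$ fixed
gives infinitely many values of $\eta$, so we may assume that $\eta\ne0$ and
$\Phi(\lambda_0)\ne0$.

For $\lambda$ near $\lambda_0$ and $\tau\in T(\qq_p)$ near $1$, the point
$\zeta_0\tau\sqrt{\Phi(\lambda)/\Phi(\lambda_0)}$ lies in $\Omega_p(\lambda)$
by continuity, the square root being taken near $1$. The lemma follows from
this and \eqref{sym}.
\end{proof}

At almost all primes we can be explicit. If $p$ is odd and $A$ is a unit at
$p$, let $T_p$ be the group of elements of norm one in $\zz_p[\sqrt A]$, and
let $T_p^1$ consist of those congruent to $1$ modulo $p$.

\begin{lemma}\label{legood}
Let $p\notin\Sigma_0$, and suppose that $s$, $A$ and $\kappa$ are units at $p$.

(i) If $\ord_p\lambda=0$, then $\Omega_p(\lambda)$ contains every point of
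$C_\lambda$ in $\zz_p[\sqrt A]$.

(ii) If $\ord_p\lambda=-1$ and $\leg{\kappa}{p}=1$, then $\Omega_p(\lambda)$
contains an orbit of $T_p^1$.

(iii) If $\ord_p\lambda=1$, $p\equiv2\pmod3$ and $\leg{-3N}{p}=1$, then
$\Omega_p(\lambda)$ contains an orbit of $T_p^1$.
\end{lemma}

\begin{proof}
(i) This is immediate from \eqref{uv}.

(ii) There is a point with $t=0$ and $r^2=\kappa(\lambda^2-N/A)$. Throughout
its orbit under $T_p^1$ we have $t\in\zz_p$ and $pr\in\zz_p$. Then
$h=(N\kappa-t^2)/(3A)$ is integral, and so are $u$ and $v$ by \eqref{uv}.

(iii) Let $\theta$ be the cube root of $N$ modulo $p$. It has the same
quadratic character as $N$, so we can solve $r_0^2\equiv-3\theta$. At
$h=\theta$ we have $U\not\equiv0$, because $s^3+8N$ is a unit. Put
$t_0\equiv-r_0V/U$. Then \eqref{ident} gives $t_0^2\equiv N\kappa-3A\theta$.
So $(t_0,r_0)$ lies on the smooth reduction of $C_\lambda$, and it lifts to
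$\zz_p$. For every lift, $h\equiv\theta$ and both numerators in \eqref{uv}
are divisible by $p$. The set of lifts is stable under $T_p^1$.
\end{proof}

\section{Existence of Seeds}

In this section we pass from $p$-adic seeds to rational ones. We begin with
three ways of recognizing a $p$-adic seed. Let $B_p$ be the set of values of
$h$ on $\sU_p$. If $p\ge5$, $N\in\zz_p$ and $\sU_p=S(\zz_p)$, then
\begin{equation}\label{units}
B_p\supset\{h\in\zz_p^\times: h^3\not\equiv N\bmod p\},
\end{equation}
since a unimodular binary quadratic form represents all units.

\begin{lemma}\label{lelocal}
(i) If $-3h$ is a nonzero square for some $h\in B_p$, then $0$ is a $p$-adic
seed. This applies whenever $p\ge5$, $N\in\zz_p$ and $\sU_p=S(\zz_p)$.

(ii) If $s^3\ne N$ and
\begin{equation}\label{vertex}
h_0=\frac{s(s^3+8N)}{4(s^3-N)}
\end{equation}
is an interior point of $B_p$, then $s$ is a $p$-adic seed.

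(iii) Let $p\notin\Sigma_0$. If $\ord_p(N-s^3)=0$ or $\leg{-3N}{p}=1$, then $s$
is a $p$-adic seed.
\end{lemma}

\begin{proof}
We have $N\kappa-3Ah=-3N\,E(h)$, where $E(h)=4(N-s^3)h+s(s^3+8N)$.

(i) For $s=0$ this is $-3h(2N)^2$. For the last assertion take $h=-3$, and
note that $u^2-9v^2$ represents all of $\zz_p$.

(ii) The linear function $E$ has a simple zero at $h_0$, so it takes values
in every square class nearby.

(iii) If $N-s^3$ is a unit, then $-3NE(h)$ is a nonzero square modulo $p$ for
$(p-1)/2$ residues $h$, and \eqref{units} omits at most four of them. If
$\ord_p(N-s^3)>0$, then $E(h)\equiv9s^4\pmod p$ for $h\in\zz_p$. If
$\ord_p(N-s^3)<0$, then $E(h)\in s^4(1+p\zz_p)$. In these two cases $E(h)$ is
a nonzero square, and so is $-3N$.
\end{proof}

We therefore need values of $N-s^3$ which avoid the primes inert in
$\qq(\sqrt{-3N})$. We use the following form of Hecke's theorem.

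\begin{quote}
{\em Let $f$ be an irreducible binary quadratic form over $\qq$, and let
$\Sigma$ be a sufficiently large finite set of places containing $\infty$.
Given a nonempty open subset of $\mathbb P^1(\qq_p)$ for each $p\in\Sigma$,
there are $\xi,\eta\in\qq$, integral outside $\Sigma$, such that $(\xi:\eta)$
lies in each of these sets and $f(\xi,\eta)$ is a $\Sigma$-unit times a prime
outside $\Sigma$.}
\end{quote}
To see this, note that over the $\Sigma$-integers $f$ is a unit times the
norm form of a quadratic field. Choose an element of that field meeting the
conditions at the finite places, and multiply it by an element close to $1$
at those places. The equidistribution of prime ideals in ray classes and
sectors \cite[Chapter XV, \S5]{La94} allows the product to lie in a given
sector and to generate a prime ideal of degree one away from $\Sigma$.

\begin{lemma}\label{leglobal}
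Suppose that $N$ is not a cube and $d=-3N$ is not a square. Let $\Sigma$ be a
finite set of places containing $\Sigma_0$ and $\infty$. For $p\in\Sigma$ let
$s_p\in\qq_p$ satisfy $s_p^3\ne N$, and suppose that
\begin{equation}\label{recip}
\prod_{p\in\Sigma}(N-s_p^3,d)_p=1 .
\end{equation}
Then there is $s\in\qq$, arbitrarily close to each $s_p$, such that $N-s^3$
is a unit at every prime $p\notin\Sigma$ with $\leg dp=-1$.
\end{lemma}

\begin{proof}
In this proof {\em inert} refers to primes $p\notin\Sigma$ with $\leg dp=-1$.
For these put $s_p=0$. Let $k=\qq(\theta)$ with $\theta^3=N$, let
$M=k(\sqrt d)$, and write a bar for conjugation of $M$ over $k$.

\medskip\noindent{\em Step 1: a quadric.}
The norm of $\theta-s$ is $N-s^3$. By \eqref{recip}, the symbols
$(\theta-s_p,d)_\fp$ at the places $\fp$ of $k$ above $\Sigma$ have product
$1$. Hence there is $c\in k^\times$ such that $(c,d)_\fp$ takes these values
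above $\Sigma$ and is $1$ elsewhere \cite[71:19]{OM63}. It follows that for
$p\in\Sigma$, and for inert $p$, we can solve
\[
c\mu_p\bar\mu_p=\theta-s_p,\qquad \mu_p\in M\otimes\qq_p .
\]
Write $c\mu\bar\mu=Q_0(\mu)+Q_1(\mu)\theta+Q_2(\mu)\theta^2$, where the $Q_i$
are quadratic forms on the six-dimensional rational space $M$. The form
$Q_2=\mathrm{Tr}_{k/\qq}(c\mu\bar\mu/3\theta^2)$ is nondegenerate. When
$Q_2(\mu)=0$ and $Q_1(\mu)\ne0$, put $s(\mu)=-Q_0(\mu)/Q_1(\mu)$. Then
$s(\mu_p)=s_p$.

\medskip\noindent{\em Step 2: a line on the quadric.}
Take a prime $p_0\notin\Sigma$ which splits completely in $M$, and a
nonresidue $\epsilon$ modulo $p_0$. In each of the three components of
$k\otimes\qq_{p_0}$, the binary form
\[
(\theta+\epsilon p_0^{-2})\xi^2-\epsilon(\theta+p_0^{-2})\eta^2
\]
is a product of two nonproportional linear forms. It is therefore the value
of $c\mu\bar\mu$ at $\mu=\xi\mu_0+\eta\mu_0'$, for suitable linearly
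independent $\mu_0,\mu_0'\in M\otimes\qq_{p_0}$. On their span $Q_2=0$ and
$Q_1=\xi^2-\epsilon\eta^2$.

The form $Q_2$ has the real zero $\mu_\infty$, so it has a rational zero by
Meyer's theorem. By weak approximation there is a zero $\mu\in M$ close to
$\mu_p$ for $p\in\Sigma$, and close to $\mu_0$ at $p_0$. Let $\Sigma_1$ be the
finite set of inert primes at which $N-s(\mu)^3$ is not a unit.

Let $Y$ be the variety of zeros of $Q_2$ which are orthogonal to $\mu$ and
not proportional to it. It is the product of an affine line and the punctured
cone over a smooth quadric surface, and it has the rational point
$\sqrt d\,\mu$. So it is smooth and rational, and satisfies weak
approximation. It has the following local points.
\begin{itemize}
\item At $p_0$ it has a point close to $\mu_0'$. This follows from the implicit
function theorem, since $\mu$ is close to $\mu_0$ and $\mu_0,\mu_0'$ are
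independent.
\item At $p\in\Sigma_1$, the plane $\qq_p(\sqrt d)\mu_p$ contains a nonzero
vector orthogonal to $\mu$. This is a zero of $Q_2$ with $s=0$. It lies on $Y$
because $s(\mu)\ne0$.
\end{itemize}
Choose $\mu'\in Y(\qq)$ close to these points. Then $Q_2$ vanishes on the span
of $\mu$ and $\mu'$, and we may write
\[
g(\xi,\eta):=c(\xi\mu+\eta\mu')(\xi\bar\mu+\eta\bar\mu')
=f_0(\xi,\eta)+f_1(\xi,\eta)\theta .
\]
The approximation at $p_0$ shows that $f_1$ is irreducible and that the
discriminant $c^2(\mu\bar\mu'-\bar\mu\mu')^2$ of $g$ is nonzero. This
discriminant lies in $d\,k^{\times2}$.

\medskip\noindent{\em Step 3: a point on the line.}
Let $\Sigma_2\supset\Sigma\cup\Sigma_1$ be large enough for Hecke's theorem to
apply to $f_1$, and such that outside $\Sigma_2$ the forms $f_0,f_1$ are
integral and the discriminant of $g$ is a unit. Choose $\xi,\eta$ by that
theorem, with $(\xi:\eta)$ near $(0:1)$ on $\Sigma_1$ and near $(1:0)$ on the
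rest of $\Sigma_2$. Let $\ell\notin\Sigma_2$ be the prime dividing
$f_1(\xi,\eta)$, and put $s=-f_0(\xi,\eta)/f_1(\xi,\eta)$. Then $s$ is close
to $s_p$ on $\Sigma$, and $N-s^3$ is a unit at the inert primes in $\Sigma_2$.

Let $p\notin\Sigma_2$ be inert. The pair $(\xi,\eta)$ is primitive at $p$, and
$g$ is anisotropic modulo every prime of $k$ of odd degree above $p$. So
$g(\xi,\eta)$ is a unit at these primes. If $p\ne\ell$, then $s$ is integral
at $p$ and $\theta-s$ is a unit at every prime of degree one above $p$. Hence
$N-s^3$ is a unit at $p$.

Finally, suppose that $\ell$ were inert. There is a prime of odd degree above
$\ell$, so $f_0(\xi,\eta)$ would be a unit at $\ell$, and
$\ord_\ell(N-s^3)=-3$. Then $\ell$ would be the only place outside $\Sigma$ at
which $(N-s^3,d)$ is $-1$. This contradicts \eqref{recip} and the product
formula.
\end{proof}

\begin{defi}\label{defadm}
The integral structure is {\em admissible} if a $p$-adic seed exists for every
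prime $p$, and there is a prime $p_*\ge5$ with $\ord_{p_*}N=1$ and
$\sU_{p_*}=S(\zz_{p_*})$.
\end{defi}

\begin{theorem}\label{thseed}
Suppose that the integral structure is admissible. Then there are a seed $s$
and primes $p,p'$, lying outside any prescribed finite set, such that
$\leg Np=-1$, $p'\equiv3\pmod4$, and
\[
\ord_pA=\ord_{p'}\kappa=1,\qquad \ord_p\kappa=\ord_{p'}A=0 .
\]
\end{theorem}

\begin{proof}
Because of $p_*$, the number $N$ is not a cube, and neither $N$ nor $-3N$ is a
square. Choose distinct large primes $p\equiv2\pmod3$ with $\leg{-3N}{p}=1$,
and $p'\equiv3\pmod4$. Then $\leg Np=-1$. Choose $s_p$ with
$\ord_p(N-s_p^3)=1$, and put $s_{p'}=p'$ and $s_\infty=0$. At each prime of
$\Sigma_0$ other than $p_*$, choose a local seed whose cube is not $N$.

Every unit $s$ is a $p_*$-adic seed, by Lemma~\ref{lelocal}(ii) and
\eqref{units}, since $h_0\equiv s/4\pmod{p_*}$. For such $s$ we have
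$(N-s^3,-3N)_{p_*}=\leg{-s}{p_*}$. We can therefore choose $s_{p_*}$ so that
\eqref{recip} holds for $\Sigma=\Sigma_0\cup\{p,p',\infty\}$.

Let $s$ be given by Lemma~\ref{leglobal}. By approximation, $A>0$, the stated
valuations hold, and $s$ is a local seed on $\Sigma_0$. By
Lemma~\ref{lelocal}(iii) it is a local seed at every other prime.
\end{proof}

\section{Pairs of Primes: Norms and Units}

This section is independent of the preceding two. Its data are as follows.
For $1\le j\le J$, the $K_j$ are distinct real quadratic fields,
$\varepsilon_j\in K_j$ is a unit of norm one and infinite order, and
$f_j(x,y)=\alpha_jx^2+\beta_jy^2$ is an integral form for which
$-\alpha_j\beta_j$ is not a square in $K_j$. The modulus $W$ is divisible by
$4$ and by all primes below $100$. The classes $c,c'$ are prime to $W$, and
\[
\gcd(c-1,W)=\gcd(c'-1,W)=2 .
\]
All large primes in these two classes split in every $K_j$. Put
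\[
\sI_j=\Big\{p\nmid W\alpha_j\beta_j:\ p\text{ is inert in }K_j,\
\leg{-\alpha_j\beta_j}{p}=1\Big\}.
\]
Up to finitely many primes, this is the set of primes in a union of residue
classes of density $1/4$.

\begin{theorem}\label{thsieve}
There is an absolute constant $J$ with the following property. Suppose that,
for every $j$ and all large distinct primes $P\equiv c$, $P'\equiv c'\pmod W$,
the number of prime factors of $f_j(P,P')$ in $\sI_j$, counted with
multiplicity, is even. Then for every large $X$ there are an index $j$ and
such primes $P,P'\in(X,2X]$ for which

(i) $f_j(P,P')$ has no prime factor in $\sI_j$;

(ii) $m=(P-1)/2$ and $m'=(P'-1)/2$ are coprime;

(iii) the orders of $\varepsilon_j$ modulo the primes above $P$ and $P'$ are
divisible by $m$ and $m'$ respectively.
\end{theorem}

Besides the Bombieri--Vinogradov theorem and the multiplicative large sieve
\cite[Theorems 17.1 and 7.13]{IK04}, the proof uses two families of sieve
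weights. Let $g$ be a multiplicative density on a set of primes below $z$, put
$V=\prod(1-g(p))$, and let $D=z^\sigma$. Both families consist of upper and
lower weights $\lambda_d^\pm$, bounded by $1$ and supported on squarefree
$d\le D$.
\begin{itemize}
\item {\em The fundamental lemma} \cite[Lemma 6.3]{IK04}. If only primes above
$100$ occur and $g(p)\le6/p$, then for $\sigma\ge100$ we have
$\sum\lambda_d^\pm g(d)=(1+O(e^{-\sigma}))V$, with an absolute constant.
\item {\em The half-dimensional sieve} \cite{Iw76},
\cite[Chapters 11 and 14]{FI10}. Suppose that
\[
\prod_{z_1\le p<z_2}(1-g(p))^{-1}\le
\Big(\frac{\log z_2}{\log z_1}\Big)^{1/2}\Big(1+\frac L{\log z_1}\Big)
\qquad(2\le z_1<z_2),
\]
and that $L$ and $1<\sigma\le2$ are fixed. Then for large $D$ we have
$\sum\lambda_d^+g(d)\ll V$ and $\sum\lambda_d^-g(d)\gg\sqrt{\sigma-1}\,V$, with
absolute constants.
\end{itemize}
By the {\em upper bound sieve} we mean the first of these, with
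$z=X^{1/1000}$ and $D=X^{1/10}$.

\begin{proof}[Proof of Theorem~\ref{thsieve}]
We shall choose absolute constants $\eta<1/4$, then $\delta<\eta/1000$, and then
$J$. The parameter $X$ is large in terms of all the data. Constants implied by
$\ll$, $\gg$ and $\asymp$ are absolute, and do not depend on $\eta,\delta,J$.
Those in $O_*(\cdot)$ and $o(\cdot)$ may depend on everything except $X$.

Put $z_1=X^\delta$ and $z_2=X^{1-2\eta}$. Let $\sP$ be the set of primes
$P\in(X,2X]$ with $P\equiv c\pmod W$ for which $(P-1)/2$ has no prime factor
below $z_1$. This condition is automatic at primes dividing $W$. Define
$\sP'$ in the same way with $c'$. For a given $j$, write $f=f_j$, $\sI=\sI_j$, and
\[
R=\frac X{\phi(W)\log X}\prod_{p<z_1,\ p\nmid W}\Big(1-\frac1p\Big),\qquad
V_\sI=\prod_{p\in\sI,\ p<X}\Big(1-\frac2p\Big),\qquad Z=R^2V_\sI .
\]
Then $Z>X^2(\log X)^{-5}$, and the upper bound sieve gives $|\sP|+|\sP'|\ll R$.
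Let $\sS$ be the set of $(P,P')\in\sP\times\sP'$ for which $f(P,P')$ has no
prime factor in $\sI$ below $z_2$.

\medskip\noindent{\em Step 1: $|\sS|\gg\sqrt\eta\,Z$, if $\delta$ is small in
terms of $\eta$.}
We sift the pairs of primes in $(X,2X]$ lying in the classes $c,c'$. For
$p<z_1$ with $p\nmid W$, we remove the pairs of nonzero residues $(x,y)$ for
which $x\equiv1$, or $y\equiv1$, or $p\in\sI$ and $f(x,y)\equiv0$. There are at
most $4(p-1)$ of these. Up to a factor $1+O(p^{-2})$, the proportion left is
$(1-1/p)^2$ for $p\notin\sI$, and $(1-1/p)^2(1-2/p)$ for $p\in\sI$. Let
$\vartheta_1$ be the indicator function of the surviving pairs, and let
$\vartheta_1^\pm$ be its bounds from the fundamental lemma, of level
$D_1=X^{\eta/2}$.

For $p\in\sI$ with $z_1\le p<z_2$, we remove the pairs with $f\equiv0$, which
have density $2/(p-1)$. Let $\vartheta_2$ be the corresponding indicator
function, and let $\vartheta_2^\pm$ be its bounds from the half-dimensional
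sieve, of level $D_2=X^{1-\eta}$. Since $\vartheta_1^+\ge0$, we have
\begin{equation}\label{vector}
\vartheta_1\vartheta_2\ \ge\
\vartheta_1^+\vartheta_2^--(\vartheta_1^+-\vartheta_1^-)\vartheta_2^+ .
\end{equation}
After summation, the first term on the right has main term $\gg\sqrt\eta\,Z$,
and the second has main term $\ll e^{-\eta/(2\delta)}Z$. It remains to bound
the remainder.

We have to count pairs with
\[
(P,P')\equiv(x,y)\pmod d,\qquad P'\equiv\nu P\pmod e ,
\]
where $d\le D_1$ and $e\le D_2$ are moduli of the two sieves. There are at most
$4^{\omega(d)}d$ choices of $(x,y)$, and at most $2^{1/\delta}$ choices of $\nu$.
Detect the second congruence by characters modulo $e$. The principal character
gives $\phi(e)^{-1}$ times a product of two counts of primes in progressions
modulo $dW$. If $E(d)$ is the largest error in such a count, the total error is
\[
O_*\Big(X\log X\sum_{d\le D_1}4^{\omega(d)}E(d)\Big)=o(Z),
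\]
by Cauchy's inequality and the Bombieri--Vinogradov theorem.

A nonprincipal character is induced by a primitive character of conductor
$q$, where $z_1\le q\le D_2$ and $q$ is prime to $dW$. For such moduli the
large sieve holds for a progression modulo $dW$ with the number of its terms
in place of its length, because multiplication by $dW$ permutes the reduced
fractions with denominator $q$. By Cauchy's inequality,
\[
\sum_{\substack{Q\le q<2Q\\ (q,dW)=1}}\frac1{\phi(q)}
\sum_{\substack{\chi\bmod q\\ \text{primitive}}}
\Big|\sum_P\chi(P)\Big|\,\Big|\sum_{P'}\chi(P')\Big|
\ll\Big(Q+\frac X{dQ}\Big)\frac Xd ,
\]
where $P$ and $P'$ run over their progressions modulo $dW$. Summing over $Q$,
the multiples $e$ of $q$, the residue classes and $d$ gives at most
$(D_1D_2X+X^2/z_1)X^{o(1)}=o(Z)$. This completes Step 1.

\medskip\noindent{\em Step 2: the number of pairs in $\sS$ with $P\ne P'$ for
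which (i) fails is $\ll\eta Z$.}
We have $|f(P,P')|\le(CX)^2$ for a constant $C$ depending on $f$. By the parity
hypothesis, if (i) fails then $f(P,P')$ has a prime factor $p\in\sI$ with
$z_2\le p\le CX$. For given $p$, the pair lies in one of two lattices
$y\equiv\nu x\pmod p$. At a nonzero vector of such a lattice, $f$ is a nonzero
multiple of $p$, so the vector has length at least a constant times $\sqrt p$.
Hence, for $d$ prime to $pW$, the number of lattice points of $(X,2X]^2$ in a
given class modulo $dW$ is
\[
\frac{X^2}{p\,d^2W^2}+O_*\Big(\frac X{\sqrt p}\Big).
\]
Apply the upper bound sieve to these lattice points. Modulo a prime
$\ell\nmid W$ we remove those with $xy\equiv0$, those with
$(x-1)(y-1)\equiv0$ if $\ell<z_1$, and those with $f\equiv0$ if $\ell\in\sI$.
The main term is $\asymp Z/p$, and the remainder is
$O_*(X^{13/10}/\sqrt p)=o(Z/p)$. Finally $\sum_{z_2\le p\le CX}1/p\ll\eta$.

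\medskip\noindent{\em Step 3: (ii) fails for $o(Z)$ pairs.}
A common prime factor $\ell$ of $m$ and $m'$ is at least $z_1$. So the number
of such pairs is $\ll\sum_{\ell\ge z_1}X^2/\ell^2\ll X^{2-\delta}$. This
includes the pairs with $P=P'$.

\medskip\noindent{\em Step 4: choice of $j$.}
Each $P\in\sP\cup\sP'$ splits completely in $K_1\cdots K_J$. Fix a prime above
it. Call $j$ {\em bad} for $P$ if $\varepsilon_j$ is an $\ell$-th power modulo
this prime, for some prime $\ell\mid(P-1)/2$. If $j$ is bad for neither $P$ nor
$P'$, then (iii) holds, since the conjugate of $\varepsilon_j$ is its inverse.

Put $r=\lceil2/\delta\rceil$ and $Y=2X^{1-\delta}$. Suppose that $r$ of the
units are $\ell$-th powers for the same $\ell$. They generate a group of order
at most $Y$ modulo the prime. By the pigeonhole principle, the prime divides
$\prod\varepsilon_j^{k_j}-1$ for a nonzero vector of $r$ exponents with
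$|k_j|\le Y^{1/r}$. This number is not zero: taking norms to each $K_j$ shows
that the units are multiplicatively independent. There are $O_*(Y)$ such
numbers, and each has $O_*(Y^{1/r})$ prime factors. So this happens for only
$O_*(X^{1-\delta/2})$ primes $P$.

Every other $P$ has at most $r^2$ bad indices, because $(P-1)/2$ has at most
$r$ prime factors. We can therefore choose $j$ so that the set $\sB$ of primes
for which $j$ is bad satisfies
\begin{equation}\label{badset}
|\sB|\ll r^2R/J .
\end{equation}

\medskip\noindent{\em Step 5: for this $j$, the number of pairs in $\sS$ for
which (iii) fails is $\ll rJ^{-1/2}Z$.}
Fix $P\in\sB\cap\sP$, and apply the upper bound sieve to the integers
$y\equiv c'\pmod W$ in $(X,2X]$. Modulo $\ell\nmid W$ we remove $0$, we remove
$1$ if $\ell<z_1$, and we remove the two roots of $f(P,y)$ if $\ell\in\sI$.
These classes are distinct unless $\ell\mid f(P,1)$. So $P$ is the first member
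of $\ll RV_\sI\,\psi(P)$ pairs in $\sS$, where
\[
\psi(P)=\prod_{\ell\in\sI,\ \ell\mid f(P,1)}\Big(1+\frac2\ell\Big),\qquad
\psi(P)^2\le\sum_{d\mid f(P,1)}\frac{5^{\omega(d)}}d .
\]
Here $d$ runs over squarefree products of primes in $\sI$. The terms with
$d>X^{1/2}$ contribute $o(1)$. For $d\le X^{1/2}$, the condition
$d\mid f(P,1)$ confines $P$ to $2^{\omega(d)}$ classes modulo $d$. By the upper
bound sieve each class contains $\ll2^{\omega(d)}R/d$ elements of $\sP$. Hence
\[
\sum_{P\in\sP}\psi(P)^2\ll R\sum_d\frac{20^{\omega(d)}}{d^2}\ll R .
\]
The claimed bound now follows from \eqref{badset} and Cauchy's inequality.
Pairs with $P'\in\sB$ are treated in the same way.

\medskip
Combining the steps, the number of pairs satisfying (i)--(iii) is at least
\[
\big(c_1\sqrt\eta-c_2\eta-c_3rJ^{-1/2}-o(1)\big)Z,
\]
with positive absolute constants $c_i$. This is positive if we choose $\eta$
small, then $\delta$ as in Step 1, and then $J$ large.
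\end{proof}

\section{Integral Points on the Surface}

We now return to the surface \eqref{surf}.

\begin{theorem}\label{thsurf}
For every admissible integral structure, $S$ has infinitely many integral points.
\end{theorem}

\begin{proof}
Let $J$ be the constant of Theorem~\ref{thsieve}.

\medskip\noindent{\em Step 1: the fields.}
Apply Theorem~\ref{thseed} successively to obtain seeds $s_1,\dots,s_J$, with
associated numbers $A_j,\kappa_j$ and primes $p_j,p_j'\notin\Sigma_0$. We require
that $A_i$ and $\kappa_i$ be units at $p_j$ and $p_j'$ for $i<j$. The fields
$K_j=\qq(\sqrt{A_j})$ are then distinct, and so are the fields
$\qq(\sqrt{A_jN})$. Let $\Sigma$ consist of $\Sigma_0$ and the primes at which
some $s_j$, $A_j$ or $\kappa_j$ is not a unit.

There is a reduced class modulo $4\prod_{p\in\Sigma}p$ whose primes $P$ satisfy
$P\equiv11\pmod{12}$, $P\not\equiv1\pmod p$ for odd $p\in\Sigma$, and
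\begin{equation}\label{chars}
\leg{-3N}P=\leg{A_j}P=\leg{\kappa_j}P=1\qquad(1\le j\le J).
\end{equation}
Indeed, start from the class $-1$ and change its residues modulo
$p_*,p_1,p_1',\dots,p_J,p_J'$, in this order, to $4$ or to a nonresidue. By
quadratic reciprocity each change can fix one symbol without affecting the
earlier ones.

For each $j$ and $p\in\Sigma$, let $\Lambda_{j,p}$ and $G_{j,p}$ be given by
Lemma~\ref{lebad}. By Dirichlet's theorem there are a $\Sigma$-unit $g_j$ and a
prime $\ell_j\notin\Sigma$ such that
\[
\lambda_j=g_j/\ell_j\in\Lambda_{j,p}\qquad\text{for all }p\in\Sigma .
\]
We may also suppose that $\leg{\kappa_j}{\ell_j}=1$. For we are free to change
the sign of the class of $\ell_j$ at $p_j'\equiv3\pmod4$, and this changes the
symbol. Let $W_0$ be a power of $\prod_{p\in\Sigma}p$, divisible by $8$, such
that $\lambda_j(1+W_0\zz_p)\subset\Lambda_{j,p}$ for all $j$ and $p\in\Sigma$.
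Lift the class above to a class $c_0$ modulo $W_0$. Put
\[
f_j(x,y)=D_j\,(N\ell_j^2y^2-A_jg_j^2x^2),
\]
where $D_j$ is a $\Sigma$-unit clearing denominators. Neither $N$ nor $A_jN$ is
a rational square, so $A_jN$ is not a square in $K_j$. The forms $f_j$ are
irreducible and pairwise nonproportional.

\medskip\noindent{\em Step 2: the class groups.}
Fix $j$, and let $T$ be the torus belonging to $K_j$. Put $G_{j,p}=T_p^1$ for
$p=\ell_j$, and $G_{j,p}=T_p$ for $p\notin\Sigma\cup\{\ell_j\}$. With
$\mathbb A_f$ the finite ad\`eles of $\qq$, let
\[
\sC_j=T(\mathbb A_f)\Big/\,T(\qq)\prod_pG_{j,p}.
\]
By Hilbert's Theorem 90, the map $\xi\mapsto\xi/\bar\xi$ makes $\sC_j$ a
quotient of the id\`ele class group of $K_j$ by an open subgroup. So $\sC_j$ is
finite, and is the Galois group of an abelian extension $H/K_j$. Let $\sC_j^+$
be the subgroup fixing $H\cap K_j(\sqrt N)$. It has index at most $2$.

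If the index is $2$, then the element $-1$ of $T(\qq_{p_j})$ has class outside
$\sC_j^+$. For it is the image of $\sqrt{A_j}$, a uniformizer at the prime above
$p_j$, and that prime is inert in $K_j(\sqrt N)$ because $\leg N{p_j}=-1$.

By Chebotarev's theorem, each $\gamma\in\sC_j^+$ is the class of infinitely many
primes $\fq$ of $K_j$ of degree one which split in $K_j(\sqrt N)$. Choose one,
and let $q=q(j,\gamma)$ be its norm. Then $q$ splits in $K_j$, and $f_j$ has a
zero modulo $q$ with both coordinates nonzero. We take these primes distinct,
and so large that they avoid $\Sigma$, the $\ell_i$, and the pairwise
resultants of the $f_i$.

Put $W=W_0\prod_{j,\gamma}q(j,\gamma)$. Choose $c\equiv c'\equiv c_0\pmod{W_0}$
so that, modulo each $q=q(j,\gamma)$, we have $f_j(c,c')\equiv0$ and
$c,c'\not\equiv0,1$. Then $q\nmid f_i(c,c')$ for $i\ne j$. Finally, let
$\varepsilon_j$ be a unit of norm one and infinite order which lies in every
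$G_{j,p}$. We now have data of the kind considered in \S4.

\medskip\noindent{\em Step 3: the parity hypothesis.}
Let $P\equiv c$ and $P'\equiv c'\pmod W$ be large distinct primes. For the
seed $s_j$ put
\[
\lambda=\lambda_jP/P',\qquad\text{so that}\qquad
\Phi(\lambda)=\frac{\kappa_jf_j(P,P')}{D_j\ell_j^2P'^2}.
\]
By Lemmas~\ref{lebad} and~\ref{legood}(ii), for $p\in\Sigma\cup\{\ell_j\}$ there
is a point $\zeta_p$ with
\begin{equation}\label{orbit}
\zeta_pG_{j,p}\subset\Omega_p(\lambda).
\end{equation}
So $(A_j,\Phi(\lambda))_p=1$ at these primes. The symbol is also $1$ at $\infty$
and at the primes split in $K_j$. At any remaining prime it equals
$(-1)^{\ord_pf_j(P,P')}$. Such a prime, if it divides $f_j(P,P')$, divides
neither $W$, nor $PP'$, nor the coefficients of $f_j$, and hence lies in
$\sI_j$. The product formula now gives the parity hypothesis of
Theorem~\ref{thsieve}.

Let $j,P,P'$ be supplied by that theorem. By part (i), all the symbols are $1$.
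So $C_\lambda$ has a rational point $\zeta_0$.

\medskip\noindent{\em Step 4: integrality away from $P$ and $P'$.}
By Lemma~\ref{legood}(ii), (iii) and \eqref{chars}, for $p=P,P'$ there is
$\zeta_p$ with $\zeta_pT_p^1\subset\Omega_p(\lambda)$. At each prime outside
$\Sigma\cup\{\ell_j,P,P'\}$, the number $\Phi(\lambda)$ is integral, and it is a
unit if $p$ is inert in $K_j$. So $C_\lambda$ has a point
$\zeta_p\in\zz_p[\sqrt{A_j}]$, and this satisfies \eqref{orbit} by
Lemma~\ref{legood}(i). Each $q=q(j,\gamma)$ divides $\Phi(\lambda)$. There we
take $\zeta_q$ to be a unit at $\fq$, so that it is divisible by $\bar\fq$.

Consider the class of $(\zeta_p/\zeta_0)_p$ in $\sC_j$. By \eqref{sym} we may
replace $\zeta_{p_j}$ by its negative, so we may suppose that this class is
$\gamma^{-1}$ with $\gamma\in\sC_j^+$. At $q=q(j,\gamma)$, multiply $\zeta_q$ by
$\pi/\bar\pi$, where $\pi$ is a uniformizer at $\fq$ and is $1$ at $\bar\fq$.
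The new point is still integral, and the class becomes trivial. Hence there is
a rational point $\zeta$ of $C_\lambda$ with $\zeta\in\zeta_pG_{j,p}$ for all
$p$. By \eqref{orbit}, $\zeta\varepsilon_j^k\in\Omega_p(\lambda)$ for every
integer $k$ and every $p\ne P,P'$.

\medskip\noindent{\em Step 5: the primes $P$ and $P'$.}
The groups $T_P/\pm T_P^1$ and $T_{P'}/\pm T_{P'}^1$ are cyclic, of odd orders
$m$ and $m'$. By Theorem~\ref{thsieve}(ii) and (iii), $\varepsilon_j$ generates
their product. So for infinitely many $k$ we have
$\zeta\varepsilon_j^k\in\pm\zeta_pT_p^1\subset\Omega_p(\lambda)$ at both $p=P$
and $p=P'$. These points map to integral points of $S$. The map is finite to
one, since $h$ determines $r^2$ and $t^2$.
\end{proof}

\section{Integers Represented by a Form}

In this section we prove the main result.

\begin{theorem}\label{thmain}
Let $a$ and $b$ be coprime nonzero integers, and let $n$ be an integer such that
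\[
a(x^3+y^3)+b(z^3+w^3)=n
\]
is soluble modulo $63$. Unless $a\equiv\pm b$ and $n\equiv\pm4a\pmod9$, this
equation has infinitely many solutions in integers.
\end{theorem}

The sums of two cubes are $0,\pm1,\pm2$ both modulo $7$ and modulo $9$. So the
congruence is automatically soluble unless $7\mid ab$ or $9\mid ab$.

The case $n=0$ is trivial, and we suppose $n\ne0$. Call a solution in $\zz_p$
{\em split} if $-ab(x+y)(z+w)$ is a nonzero square in $\qq_p$. One local lemma
is needed.

\begin{lemma}\label{lesplit}
Under the hypotheses of Theorem~\ref{thmain}, a split solution exists for every
$p\mid6ab$, except possibly when $p=3$, $\ord_3(ab)=1$ and $3\nmid n$.
\end{lemma}

\begin{proof}
By symmetry suppose that $p\nmid a$. It is enough that $n/a=x^3+y^3$ be soluble
in $\zz_p$. For then we take $w=0$ and $z$ small, in the required square class,
and adjust $(x,y)$ slightly. This does not change the square class of $x+y\ne0$.

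For $p\ne3$, Hensel's lemma reduces this to finding a solution
$(x,y)\not\equiv(0,0)$ modulo $p$. If $p\mid n$, take $(1,-1)$. Otherwise, for
$p=2,5$ every residue is a cube. For $p\ge11$ the curve has at least
$p-2-2\sqrt p>0$ affine points. For $p=7$ we have $7\mid b$, and we use the
hypothesis.

Now let $p=3$. The cubes of units in $\zz_3$ form the classes $\pm1$ modulo $9$.
This gives two facts.
\begin{itemize}
\item Every $r\equiv\pm1,\pm2\pmod9$ is $x^3+y^3$ with $x+y\equiv r\pmod 3$.
\item Every nonzero $r\in9\zz_3$ is $x^3+y^3$ with $x+y\in3r\,\qq_3^{\times2}$.
Take $y=-1$ and $x^3=1+r$; then $x^2+x+1\equiv3\pmod9$.
\end{itemize}
We may therefore suppose that $n/a\equiv\pm3$ or $\pm4\pmod9$. Then $9\nmid b$,
by solubility modulo $9$.

Suppose that $3\nmid b$. We may likewise suppose that $n/b\equiv\pm3$ or
$\pm4$. As the triple is not exceptional, $3\mid n$. Take
$r,r'\equiv\pm1,\pm2\pmod9$ with $ar\equiv1$ and $br'\equiv-1\pmod3$. Each of
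$ar$ and $br'$ fills two of the three possible classes modulo $9$, so we can
arrange that $ar+br'=n$. The first fact gives a solution with
$-ab(x+y)(z+w)\equiv1\pmod3$.

The remaining case to be treated is $\ord_3b=\ord_3n=1$. Take
$r'\equiv\pm1,\pm2\pmod9$ with $r'\equiv n/b\pmod3$. Then $r=(n-br')/a$ fills two
of the three classes modulo $27$ in $9\zz_3$. By the two facts, we need
$-3abrr'$ to be a nonzero square. This prescribes for $r$ a fixed square class
of even valuation. That square class meets $27\zz_3$ and one of the other two
classes modulo $27$, so a suitable $r$ is available.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
We may suppose that $3\nmid a$. Fix $x+y=\alpha\ne0$, and put
\[
\beta=z+w,\qquad e=\frac{3a\alpha}b,\qquad N_0=\frac{4n-a\alpha^3}b .
\]
The equation becomes
\begin{equation}\label{slice}
e(x-y)^2+3\beta(z-w)^2+\beta^3=N_0 .
\end{equation}
This is the surface \eqref{surf}, with
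\[
u=e^2(x-y),\qquad v=e(z-w),\qquad h=e\beta,\qquad N=e^3N_0 .
\]
Let $\sU_p$ be the set of points with $x,y,z,w\in\zz_p$. When $\alpha$ is an
integer and $N_0\ne0$ this is an integral structure, with $\sU_p=S(\zz_p)$ and
$N\in\zz_p$ for $p\nmid6ab\alpha$. By Theorem~\ref{thsurf}, it suffices to choose
$\alpha$ so that the structure is admissible.

For $p\mid6ab$, let $\alpha_p$ be the value of $x+y$ at a split solution. In the
case excepted in Lemma~\ref{lesplit}, put $\alpha_3=n/a$ instead. Choose a prime
$p_*\equiv2\pmod3$ not dividing $6abn$, and a unit $\alpha_{p_*}$ with
$\ord_{p_*}(4n-a\alpha_{p_*}^3)=1$. By Dirichlet's theorem we can approximate
all of these by an integer
\[
\alpha=\ell\prod_{p\mid6ab}p^{\ord_p\alpha_p},
\]
where $\ell$ is a large prime. Then $p_*$ is as required in
Definition~\ref{defadm}. We check that a $p$-adic seed exists for every $p$.

\medskip\noindent{\em The primes $p\nmid6ab\ell$.}
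Lemma~\ref{lelocal}(i) applies directly.

\medskip\noindent{\em The primes $p\mid6ab$ with a split solution.}
Here $(z,w)\ne(0,0)$, so the solution can be perturbed to a split solution with
$x+y=\alpha$. Then $-3h=-9a\alpha\beta/b$ is a nonzero square, and
Lemma~\ref{lelocal}(i) applies again.

\medskip\noindent{\em The prime $3$, when $\ord_3b=1$ and $3\nmid n$.}
Here $e$ is a unit, $N\in\zz_3$ and $\sU_3=S(\zz_3)$. Every
$h\equiv N-1\pmod3$ lies in $B_3$, since $N-h^3\equiv1\pmod3$ is a square. For
$s=N-1$, formula \eqref{vertex} gives $h_0\equiv N-1\pmod3$. So
Lemma~\ref{lelocal}(ii) applies.

\medskip\noindent{\em The prime $\ell$.}
The number $N_0$ is a unit at $\ell$. Consider the rational functions
\[
\beta_0(\sigma)=\frac{\sigma(\sigma^3+8N_0)}{4(\sigma^3-N_0)},\qquad
\varphi(\sigma)=\frac{N_0-\beta_0(\sigma)^3}{3\beta_0(\sigma)}
\]
modulo $\ell$. The function $\varphi$ has bounded degree and a simple pole at
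$0$. Since $\ell$ is large, Weil's bound for character sums gives
$\sigma\in\zz_\ell$ for which $\sigma^3-N_0$ and $\beta_0(\sigma)$ are units and
$\varphi(\sigma)$ is a nonzero square modulo $\ell$. By Hensel's lemma,
\eqref{slice} is soluble in $\zz_\ell$, with $x=y$, for every
$\beta\equiv\beta_0(\sigma)\pmod\ell$. For $s=e\sigma$ we have
$h_0=e\beta_0(\sigma)$, which is therefore an interior point of $B_\ell$. So
Lemma~\ref{lelocal}(ii) applies.
\end{proof}

\paragraph{Remark.}
Let $F=x^3+y^3+3z^3+3w^3$. Suppose that $F(\mathbf pt+\mathbf r)$ has degree at
most one in $t$, where $\mathbf p,\mathbf r\in\zz^4$ and $\mathbf p$ is
primitive. Then $F(\mathbf p)=0$ and
\[
p_1^2r_1+p_2^2r_2+3p_3^2r_3+3p_4^2r_4=0 .
\]
If $3\nmid p_1$, then $3\nmid p_2$ and $3\mid r_1+r_2$, so $3\mid F(\mathbf r)$.
If $3\mid p_1$, then $3\mid p_2$ and $3\nmid p_3p_4$. In that case
$3\mid r_3+r_4$, so $F(\mathbf r)\equiv r_1^3+r_2^3\pmod9$. Thus
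$F(\mathbf r)\not\equiv\pm4\pmod9$, as asserted in the introduction.

\section{Open questions}

We end with some problems which the method leaves unsolved.

(1) Is \eqref{main} soluble for the exceptional triples? For these,
Theorem~\ref{thsurf} does not apply to any of the surfaces \eqref{slice},
because there is no $3$-adic seed. Indeed, every solution in $\zz_3$ has
$ax\equiv ay\equiv bz\equiv bw\not\equiv0\pmod3$. Hence $N_0=\theta^3$ for some
$\theta\equiv\beta\pmod9$. For $s=e\sigma$, the square class of $N\kappa-3Ah$ is
that of
\[
-\big((\sigma-\theta)^2-3\theta^2\big)^2-4(\beta-\theta)(\theta^3-\sigma^3).
\]
The second term always has larger valuation than the first, so the class is
that of $-1$. Curves which do not lie in a hyperplane $x+y=\alpha$ or
$z+w=\beta$ may be needed.

(2) How large is the smallest solution of \eqref{main}? Our solutions involve
high powers of a unit, and we have made no attempt to bound them. Is there
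always a solution of size polynomial in $|abn|$, under the hypotheses of
Theorem~\ref{thmain}?

(3) Can every solution of \eqref{main} in $\prod_p\zz_p$ be approximated by
integer solutions? We have used only a restricted supply of local points.

(4) Does the integral Hasse principle hold for every diagonal cubic form in
four variables? Our construction uses the rational line $x+y=z+w=0$ at
infinity, which a general diagonal form does not have.

\end{document}
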